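\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Hp}{\mathbb H^2}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}

\title{\bf Harmonic maps on the hyperbolic plane under the wave map equation: asymptotic stability in the whole subcritical range, and failure of soliton resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove that every finite energy harmonic map from $\Hp$ into a nonpositively curved manifold of bounded geometry is asymptotically stable under the wave map equation. The perturbation need only be small in $H^s\times H^{s-1}$ for some $s>1$, and it scatters in that norm. Uniform convergence fails for $s=1$. Smallness cannot be dropped either: we construct time-periodic wave maps $\R\times\Hp\to\Hp$ of finite energy, and compactly supported perturbations of a constant map which do not scatter. This disproves the non-equivariant soliton resolution conjecture in its general form.

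\section{Introduction}

Let $N$ be a complete Riemannian manifold. A map $u:\R\times\Hp\to N$ is a wave map if it is a critical point of $\iint(|du|^2-|\partial_tu|^2)$, where $d$ is the spatial differential. The Euler--Lagrange equation is
\begin{equation}\label{WM}
\nabla_t\partial_tu=\tau(u),
\end{equation}
where $\tau$ is the tension field. The static solutions are the harmonic maps. Many of these have finite energy, for example $Q_\nu(z)=\nu z$, $0\le\nu<1$, between Poincar\'e disks.

Lawrie, Oh and Shahshahani \cite{LOS3} proposed that, for $N=\Hp$, every finite energy solution resolves into a harmonic map plus radiation. In \cite{LMZ} their conjecture is recorded in the following form.

\medskip\noindent{\bf Conjecture 1.1.} Let $Q:\Hp\to\Hp$ be harmonic. Every wave map whose data $(u_0,u_1)$ have finite energy and satisfy $u_0=Q$ off a compact set scatters to $Q$ as $t\to\infty$.

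\medskip
Li \cite{Li1} proved a perturbative version. There $Q:\Hp\to\Hp$ is \emph{admissible}, which requires a bounded image and exponential decay of $dQ$. The perturbation lies in $H^3\times H^2$ and is small in $H^2\times H^1$. The conclusion is that $u(t)\to Q$ uniformly. We extend this theorem to the largest possible range of Sobolev exponents, and we show that the conjecture is false.

Write $u=\exp_Qv$, where $v$ is a section of $Q^*TN$. We identify $v$ with an $\R^n$-valued function through the frame of Lemma \ref{gauge}. The connection coefficients of this frame are bounded with all derivatives, so the Sobolev norms of $v$ are equivalent to the covariant ones. Put
$$v[t]=(v(t),\partial_tv(t)),\qquad \|(v_0,v_1)\|_\sigma=\|v_0\|_{H^\sigma}+\|v_1\|_{H^{\sigma-1}}.$$
A \emph{free wave} is a solution of $\partial_t^2v=\Delta v$.

\begin{theorem}\label{T1}
Let $N$ have nonpositive sectional curvature, and assume that its curvature tensor and all its covariant derivatives are bounded. Let $Q:\Hp\to N$ be any harmonic map of finite energy, and let $1<s\le2$. There is $\varepsilon_0>0$ such that, if $\varepsilon=\|U\|_s\le\varepsilon_0$, then \eqref{WM} has a global solution $u=\exp_Qv$ with $v[0]=U$ and $v[\cdot]\in C(\R;H^s\times H^{s-1})$. It satisfies
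\begin{equation}\label{bound}
\sup_t\|v[t]\|_s+\|v\|_{L^2_tL^\infty_x}\lesssim\varepsilon,
\end{equation}
\begin{equation}\label{unif}
\lim_{t\to\pm\infty}\ \sup_{x}\,d\big(u(t,x),Q(x)\big)=0.
\end{equation}
Moreover there are free waves $v^\pm$ with $\|v[t]-v^\pm[t]\|_s\to0$ as $t\to\pm\infty$.
\end{theorem}

If $U\in H^3\times H^2$, the solution stays in this class, in which it is unique. In general it is the unique limit of such solutions, locally uniformly in time.

\begin{theorem}\label{T2}
\begin{enumerate}
\item[(a)] Let $N=\mathbb H^n$, $n\ge2$. Let $Q$ be a finite energy harmonic map into a totally geodesic $\Sigma\subset N$ of codimension two (a point if $n=2$). For every $R>0$ there are $c>0$ and smooth data, equal to $(Q,0)$ off a compact set, such that
$$\sup_x d(u(t),Q)>R,\qquad \|d(u(t),Q)\|_{L^4}\ge c$$
at every time of the maximal interval of smooth existence.
\item[(b)] Let $N=\Hp$, with polar coordinates $(\varrho,\vartheta)$. For every $\omega\in(0,\frac12)$ there is a nonzero radial $\psi\ge0$ in $\bigcap_kH^k(\Hp)$ such that $(\varrho,\vartheta)=(\psi(x),\omega t)$ is a smooth time-periodic wave map of finite energy.
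\item[(c)] Let $Q$ be constant. There are smooth global solutions with $\|v[0]\|_1$ arbitrarily small and $\limsup_{t\to\infty}\sup_xd(u(t),Q)=\infty$.
\end{enumerate}
\end{theorem}

Free waves of finite energy tend to zero in $L^4$, by Lemma \ref{disp} and density. So the solutions in (a) either become singular or fail to scatter in the energy space. In both cases Conjecture 1.1 fails for $Q=Q_0$. The solutions in (b) are globally smooth, and they do not resolve into a harmonic map and radiation. Part (c) shows that Theorem \ref{T1} is false for $s=1$.

\begin{remark}\rm
For admissible $Q$ and small perturbations, the norm used in \cite{Li1} is equivalent to $\|v[0]\|_2$. So the case $s=2$, $N=\Hp$ of Theorem \ref{T1} contains the theorem of \cite{Li1}. Finite energy allows $Q$ to have unbounded image and imposes no rate of decay on $dQ$. By interpolation, for data in a bounded subset of $H^3\times H^2$ it is enough to assume smallness in the energy norm.
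\end{remark}

\begin{remark}\rm
Part (a) applies to every finite energy harmonic map $Q:\Hp\to\Hp$ once the target is enlarged to $\mathbb H^4$. For the target $\Hp$ itself it applies only to constant $Q$. We do not decide Conjecture 1.1 for $Q_\nu$ with $0<\nu<1$, which is the case quoted in \cite{Li1}, nor the equivariant conjecture of \cite{LOS2}. We also do not decide whether scattering in the energy norm holds for $s=1$.
\end{remark}

\subsection{Outline of the proof and main ideas}

We work directly with $v$ and do not use the caloric gauge. The linear part of its equation is $\partial_t^2+L$, where $L$ is a matrix magnetic Schr\"odinger operator. In a frame parallel along the geodesics issuing from a point at infinity, finite energy alone makes $L$ a short range perturbation of $-\Delta$. The resolvent is then controlled near the bottom of the spectrum by positivity, and at all other frequencies by one Carleman estimate in horocyclic coordinates. This gives Kato smoothing, and an $L^2_tL^q_x$ estimate whose loss of derivatives tends to zero as $q\downarrow2$.

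The null structure is used only on space-time cells of a fixed size. On each cell the nonlinear effect in $H^s$ is bounded by the local $H^s$ norm times lower, local $H^{s'}$ norms, where $1<s'<s$. The gap $s-s'$ pays for the loss in the linear estimate, and a discrete Duhamel formula sums the cells.

Theorem \ref{T2} rests on the charge $J$ associated with rotations of the target. The spectral gap $1/4$ forces $|J|\le(2+o(1))\mathcal E$ for waves of small amplitude and energy $\mathcal E$. Since circles in the target grow exponentially, large rotating data violate this inequality.

\subsection{History}

For equivariant maps into $\Hp$, the stability of $Q_\nu$ in the energy space was proved in \cite{LOS1}. Large data scattering was proved in \cite{LOS2} for $\nu\le0.577$. Without symmetry, \cite{LMZ} treats small harmonic maps and \cite{Li1} treats admissible ones. The strongest earlier statement known to us is \cite[Remark 1.2]{Li2}. It asserts scattering in $H^1\times L^2$ for admissible maps into nonpositively curved surfaces, again for perturbations small in $H^2\times H^1$. Related results for Schr\"odinger maps are in \cite{LLOS,Li2}. Local well-posedness for $s>1$ is due to Klainerman and Selberg on flat space (see \cite{KS}), and to Gavrus, Jao and Tataru \cite{GJT} on curved space. We use the estimates of \cite{GJT}.

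Several ideas below are borrowed. The combination of diamagnetic positivity and Kato smoothing is that of \cite{Li1}, and the passage from smoothing to Strichartz estimates follows \cite{RS}. The Carleman argument adapts the energy method of \cite{CV,Da}. Comparing energy with charge is Coleman's criterion for Q-balls \cite{Co}. Rotating wave maps $\R\times\mathbb S^2\to\mathbb S^2$ were constructed in \cite{STZ}, and inequality \eqref{PS} and elliptic problems like \eqref{ell} were studied in \cite{MS}. For Schr\"odinger maps on $\R^2$, rotating waves were recently used to obstruct scattering in \cite{CH,We}.

Section 2 fixes the gauge and derives the equation for $v$. Sections 3 and 4 contain the linear theory. Theorems \ref{T1} and \ref{T2} are proved in Sections 5 and 6.

\section{Notations and Preliminaries}

In Sections 2--5, $N$, $Q$ and $s$ are as in Theorem \ref{T1}, and constants may depend on them. We set $s'=(1+s)/2$.

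\subsection{Hyperbolic plane and dispersive estimates}

We use global coordinates $(b,y)\in\R^2$ in which the metric is $db^2+e^{2b}dy^2$, and we let $o=(0,0)$. The orthonormal frame $E_1=\partial_b$, $E_2=e^{-b}\partial_y$ has bounded covariant derivatives of all orders, and $[E_1,E_2]=-E_2$. Recall that $-\Delta\ge\frac14$. Let $D=\sqrt{-\Delta}$ and $W^{\sigma,q}=D^{-\sigma}L^q$. For $1<q<\infty$ these are the usual Sobolev spaces.

\begin{lemma}[\cite{AP}]\label{disp}
If $2<q<\infty$ and $\sigma=2-4/q$, then
$$\|D^{-\sigma}e^{itD}\|_{L^{q'}\to L^q}\lesssim\langle t\rangle^{-3/2}.$$
\end{lemma}

For $|t|\ge2$ this is the dispersive estimate of \cite[Section 4]{AP}, which holds for all $\sigma\ge3(\frac12-\frac1q)$. For $|t|\le2$ it follows from the embeddings $L^{q'}\subset H^{-\sigma/2}$ and $H^{\sigma/2}\subset L^q$.

\subsection{Gauges}

Let $W$ be the convolution of
$$x\longmapsto e^{-d(x,o)}+\int_{\Hp}e^{-d(x,x')}|dQ(x')|^2dx'$$
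with a smooth, nonnegative, compactly supported radial bump. The logarithm of the displayed function is Lipschitz. So $W$ is comparable to it, and $|\nabla^kW|\lesssim_kW$. Since $e^{-d(\cdot,o)}\in L^p$ for $p>1$, and since $b$ is $1$-Lipschitz,
\begin{equation}\label{W}
\begin{gathered}
W\in L^p\quad(1<p\le\infty),\\
W\lesssim m(b):=e^{-|b|}+\int_{\Hp}e^{-|b-b(x')|}|dQ(x')|^2dx'.
\end{gathered}
\end{equation}
The function $m$ is positive, continuous and integrable on $\R$, and it tends to zero at $\pm\infty$.

In an orthonormal frame of $Q^*TN$ the pullback connection is $\DD=d+A$, with $A$ skew-symmetric. Let $F$ be its curvature evaluated on $(E_1,E_2)$. The Jacobi operator of $Q$ is
$$L=\DD^*\DD+V,\qquad Vv=-\sum_j\mathbf R\big(v,dQ(E_j)\big)dQ(E_j),$$
and $V\ge0$ by the curvature assumption.

\begin{lemma}\label{gauge}
There is a smooth orthonormal frame in which $A(E_1)=0$ and, for all $k$,
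$$|\nabla^kA|+|\nabla^kF|+|\nabla^kV|+|\nabla^kdQ|^2\lesssim_kW.$$
\end{lemma}

\begin{proof}
Let $g(x)=\int_{B(x,1)}|dQ|^2$, so that $g\lesssim W\lesssim1$. Bochner's formula gives $\Delta|dQ|^2\ge-2|dQ|^2$. The mean value inequality and interior estimates for the elliptic system satisfied by $dQ$ then give $|\nabla^kdQ|^2\lesssim_kg$. The tensors $F$ and $V$ are quadratic in $dQ$, so their covariant derivatives are $O(g)$.

Start with a frame that is parallel along the lines $y=\text{const}$. Then $A(\partial_b)=0$ and $\partial_bA(\partial_y)=e^bF$. By induction on $l$, $\partial_y^l(e^bF)=O(e^b)$ for $b\le0$, locally uniformly in $y$. So $A(\partial_y)$ has a smooth limit as $b\to-\infty$. We make this limit zero by a rotation depending only on $y$, found by solving a linear ODE. Then $a=A(E_2)$ satisfies $E_1a+a=F$ and
$$E_2^la(b,y)=\int_{-\infty}^be^{-(l+1)(b-b')}(E_2^lF)(b',y)\,db'.$$
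If $E_2^ja$ is bounded for $j<l$, then $|E_2^lF|\lesssim g$. The curve $b'\mapsto(b',y)$ is a unit speed geodesic, so it spends time at most $2$ in any unit ball. By Fubini's theorem,
$$|E_2^la(b,y)|\lesssim\int_{-\infty}^be^{-(b-b')}g(b',y)\,db'\lesssim W(b,y).$$
By induction this holds for all $l$. The other derivatives are obtained from $E_1a=F-a$ and $[E_1,E_2]=-E_2$.
\end{proof}

In this frame $L=-\Delta+P$, where $P$ is a first order operator whose coefficients are $O(W)$ with all derivatives. The operator $L$ is self-adjoint on the domain $H^2$, and $L\ge\frac14$ by the diamagnetic inequality $|\nabla|v||\le|\DD v|$. By interpolation, $\|L^{\sigma/2}f\|_{L^2}\sim\|f\|_{H^\sigma}$ for $0\le\sigma\le2$.

\subsection{Master equation}

Let $\mathcal Q(v,v)$ denote the collection of null forms $-\partial_tv^i\partial_tv^j+\nabla v^i\cdot\nabla v^j$.

\begin{lemma}\label{master}
For $|v|\le1$, the map $u=\exp_Qv$ solves \eqref{WM} if and only if $\partial_t^2v+Lv=\mathcal N(v)$, where
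$$\mathcal N(v)=G_1(x,v)[v,\mathcal Q(v,v)]+W^{1/2}G_2(x,v)[v,\nabla v]+W^{1/2}G_3(x,v)[v,v].$$
Here the $G_i$ are bilinear forms depending smoothly on $(x,v)$, and they are bounded with all derivatives.
\end{lemma}

\begin{proof}
Put $\Phi(x,v)=\exp_{Q(x)}v$. By the chain rule, \eqref{WM} is equivalent to
$$\partial_t^2v=\Delta v+\Gamma(x,v)\mathcal Q(v,v)+B(x,v)\nabla v+C(x,v).$$
Here $\Gamma$ stands for the Christoffel symbols of $N$ in normal coordinates at $Q(x)$, and
$$B=2(\partial_v\Phi)^{-1}\nabla_x\partial_v\Phi,\qquad C=(\partial_v\Phi)^{-1}\tau(\Phi(\cdot,v)).$$
By the Jacobi equation and the assumptions on $N$, the exponential map has bounded derivatives of all orders as a function of an orthonormal frame of $N$ and of $|v|\le1$. Its $v$-differential has a bounded inverse. Hence $\Gamma$ is bounded with all derivatives.

Each term of $B$ and $C$ contains an $x$-derivative of the frame along $Q$, that is, a factor $\nabla^kdQ$ or $\nabla^kA$. So $B$ and $C$ are $O(W^{1/2})$ with all derivatives. Finally $\Gamma(x,0)=0$, $C(x,0)=0$, and the linearization of the right side at $v=0$ is $-Lv$. Taylor's formula completes the proof.
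\end{proof}

\section{Resolvent Estimates for Magnetic Schr\"odinger Operators}

Write $R(z)=(L-z)^{-1}$ and $R_0(z)=(-\Delta-z)^{-1}$, acting on $\mathbb C^n$-valued functions.

\subsection{Small frequency estimates}

\begin{lemma}\label{low}
There is $k_0\in(0,\frac14)$ such that $\|W^{1/2}R(z)W^{1/2}\|_{L^2\to L^2}\lesssim1$ whenever $\operatorname{Im}z>0$ and $|z-\frac14|\le2k_0^2$.
\end{lemma}

\begin{proof}
For $\operatorname{Im}\zeta>0$ we have
$$R_0(\zeta^2)=\int_0^\infty e^{i\zeta t}D^{-1}\sin(tD)\,dt.$$
By Lemma \ref{disp} with $q=4$, this extends to a bounded continuous function of $\zeta$ in the closed upper half-plane, with values in $\mathcal L(L^{4/3},L^4)$.

In particular $R_0(z_0):L^{4/3}\to L^4$ is bounded uniformly for real $z_0\in(0,\frac14)$. Hence so is $R_0(z_0)^{1/2}:L^2\to L^4$. Letting $z_0\uparrow\frac14$, we get
\begin{equation}\label{PS}
\|f\|_{L^4}^2\lesssim\|\nabla f\|_{L^2}^2-\tfrac14\|f\|_{L^2}^2.
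\end{equation}
Applied to $f=|v|$, this gives $\|v\|_{L^4}^2\lesssim\langle(L-\frac14)v,v\rangle$. So $R(z_0):L^{4/3}\to L^4$ is also bounded uniformly in $z_0<\frac14$.

Define
$$\|f\|_{\mathcal X}=\|W^{-1/2}f\|_{L^2},\qquad\|v\|_{\mathcal Y}=\|W^{1/2}(|v|+|\nabla v|)\|_{L^2}.$$
The operator $P$ is bounded from $\mathcal Y$ to $\mathcal X$. Since $W\in L^2$, we have $\|f\|_{L^{4/3}}\lesssim\|f\|_{\mathcal X}$ and $\|W^{1/2}v\|_{L^2}\lesssim\|v\|_{L^4}$. For $v\in H^2$ and $|z|\le1$, pairing $(L-z)v$ with $Wv$ gives
$$\|v\|_{\mathcal Y}\lesssim\|W^{1/2}v\|_{L^2}+\|W^{1/2}(L-z)v\|_{L^2},$$
and the same holds with $-\Delta$ in place of $L$. It follows that $R(z_0):\mathcal X\to\mathcal Y$ is uniformly bounded.

Let $T=R_0(z)-R_0(z_0)$. Then $(-\Delta-z)T=(z-z_0)R_0(z_0)$. Together with the continuity of $R_0$, this shows that $\|T\|_{\mathcal X\to\mathcal Y}\to0$ as $z,z_0\to\frac14$.

Now let $f\in\mathcal X$ and $v=R(z)f\in H^2$. Then
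$$(1+R_0(z_0)P)v=R_0(z_0)f+T(f-Pv).$$
On $H^2$ the inverse of $1+R_0(z_0)P$ is $1-R(z_0)P$. Hence
$$v=R(z_0)f+(1-R(z_0)P)\,T(f-Pv).$$
For $z$ and $z_0$ close to $\frac14$ the term containing $Pv$ can be absorbed, and $\|v\|_{\mathcal Y}\lesssim\|f\|_{\mathcal X}$.
\end{proof}

\subsection{Intermediate and high frequency estimates}

\begin{lemma}\label{high}
For $k\ge k_0$ and $0<\epsilon\le1$,
$$\|m^{1/2}R(\tfrac14+k^2+i\epsilon)m^{1/2}\|_{L^2\to L^2}\lesssim k^{-1}.$$
\end{lemma}

\begin{proof}
{\bf Step 1. The weights.} Fix $C_0$ with $|V|+|F|\le C_0m$. Let $\eta=\min(k_0,\frac1{16})$ and $p(b)=K_1e^{-\eta\langle b\rangle}$, so that $|p'|\le\eta p$. Since $m\to0$ at $\pm\infty$, we can choose $K_1$ so that $3C_0^2m^2\le\frac14(k_0^2+p^2)$ on $\R$. Let $\beta=\min(1,K_2(m+p))$. For $K_2\ge1$ large enough,
\begin{equation}\label{weights}
2\eta p^2+\tfrac14\eta^2p+3C_0^2m^2/\beta\le\tfrac12\beta(k_0^2+p^2).
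\end{equation}
Indeed, where $\beta=1$ this follows from the choice of $\eta$ and $K_1$. Where $\beta<1$, the left side is at most $p+3C_0^2m$, while the right side is at least $\frac12K_2k_0^2(m+p)$.

Put $\varphi=\int_0^bp$ and $\mu=\exp\int_0^b\beta$. As $p,\beta\in L^1(\R)$, we have $e^\varphi\sim1$ and $\mu\sim1$. Also $\beta\gtrsim m$.

{\bf Step 2. The energy identity.} Let $v\in C_c^\infty$ and $f=(L-\frac14-k^2-i\epsilon)v$. Set
$$w=e^{b/2+\varphi}v,\qquad g=e^{b/2+\varphi}f,\qquad\DD_2=E_2+a.$$
In Steps 2 and 3, unlabelled norms and inner products are those of $L^2(dy)$, and a prime denotes $\partial_b$. Since $A(E_1)=0$,
$$w''=2pw'+(-\DD_2^2+V+p'-p^2-k^2-i\epsilon)w-g.$$
Let $\alpha=\|\DD_2w\|$ and
$$\mathsf e(b)=\|w'\|^2+(k^2+p^2)\|w\|^2-\alpha^2.$$
Using $(\DD_2w)'=\DD_2w'-\DD_2w+Fw$, we find
\begin{align*}
\mathsf e'={}&4p\|w'\|^2+2\alpha^2+2pp'\|w\|^2\\
&+2\operatorname{Re}\langle(V+p'-i\epsilon)w-g,w'\rangle-2\operatorname{Re}\langle Fw,\DD_2w\rangle.
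\end{align*}
We bound the error terms by
\begin{align*}
2C_0m\|w\|\alpha&\le\alpha^2+C_0^2m^2\|w\|^2,\\
2\eta p\|w\|\|w'\|&\le4p\|w'\|^2+\tfrac14\eta^2p\|w\|^2,\\
2C_0m\|w\|\|w'\|&\le\tfrac12\beta\|w'\|^2+2C_0^2m^2\beta^{-1}\|w\|^2.
\end{align*}
Since $\beta\le1$, these bounds and \eqref{weights} give
$$\mu^{-1}(\mu\mathsf e)'=\mathsf e'+\beta\mathsf e\ge\tfrac12\beta\big(\|w'\|^2+k^2\|w\|^2\big)-2\big(\epsilon\|w\|+\|g\|\big)\|w'\|.$$
Multiply by $\mu$ and integrate over $\R$. We obtain
\begin{equation}\label{M}
M^2:=\int m\big(\|w'\|^2+k^2\|w\|^2\big)db\lesssim\int\big(\epsilon\|w\|+\|g\|\big)\|w'\|\,db.
\end{equation}
By density, \eqref{M} holds for all $v\in H^2$.

{\bf Step 3. Conclusion.} Let $I=|\int_{\Hp}f\cdot\bar v|$. The imaginary and real parts of this integral give
$$\epsilon\|v\|_{L^2}^2\le I,\qquad\|\DD v\|_{L^2}^2\lesssim k^2\|v\|_{L^2}^2+I.$$
Therefore
$$\epsilon\int\|w\|\|w'\|\,db\lesssim\epsilon\|v\|_{L^2}\big(k\|v\|_{L^2}+I^{1/2}\big)\lesssim kI\lesssim\|m^{-1/2}f\|_{L^2}M.$$
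By the Cauchy--Schwarz inequality, $\int\|g\|\|w'\|\,db$ obeys the same bound. Thus $k\|m^{1/2}v\|_{L^2}\lesssim M\lesssim\|m^{-1/2}f\|_{L^2}$.
\end{proof}

\section{Smoothing Effects and Strichartz Estimates}

\begin{proposition}\label{smooth}
For $0\le\sigma\le2$,
$$\|W^{1/2}e^{it\sqrt L}f\|_{L^2_tH^\sigma_x}\lesssim\|f\|_{H^\sigma}.$$
The same holds with $D$ in place of $\sqrt L$.
\end{proposition}

\begin{proof}
By Lemmas \ref{low} and \ref{high} and \eqref{W},
$$\|W^{1/2}R(\lambda+i\epsilon)W^{1/2}\|\lesssim\lambda^{-1/2}\qquad(\lambda\ge\tfrac14-k_0^2,\ 0<\epsilon\le k_0^2).$$
Stone's formula then gives $\|W^{1/2}1_I(\sqrt L)W^{1/2}\|\lesssim|I|$ for every interval $I$. By Kato's theorem \cite[Theorem XIII.25]{ReS}, this is equivalent to the case $\sigma=0$.

The case $\sigma=2$ follows from the elliptic estimate
$$\|W^{1/2}v\|_{H^2}\lesssim\|W^{1/2}Lv\|_{L^2}+\|W^{1/2}v\|_{L^2},$$
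and the other cases follow by interpolation. The argument also applies with $A=V=0$ and the same $W$.
\end{proof}

Let $S(t)$ be the propagator on Cauchy data for $\partial_t^2v+Lv=0$. It is bounded uniformly in $t$ for each norm $\|\cdot\|_\sigma$, $1\le\sigma\le2$. Define $q>2$ by $2-4/q=s-s'$.

\begin{proposition}\label{strich}
Let $v[t]=S(t)U$. Then
$$\int_\R\Big(\|W^{1/2}v[t]\|_s^2+\|v[t]\|^2_{W^{s',q}\times W^{s'-1,q}}\Big)dt\lesssim\|U\|_s^2.$$
Moreover $v[t]$ is asymptotic in $\|\cdot\|_s$ to a free wave as $t\to\infty$, and likewise as $t\to-\infty$.
\end{proposition}

\begin{proof}
The first term is controlled by Proposition \ref{smooth}. It follows that $Pv=W^{1/2}f$ with $\|f\|_{L^2_tH^{s-1}}\lesssim\|U\|_s$.

All derivatives of $W^{1/2}$ lie in $L^r$ for every $r>2$. By H\"older's inequality and interpolation, multiplication by $W^{1/2}$ maps $H^{s-1}$ to $W^{s-1,q'}$. Hence $\|Pv\|_{L^2_tW^{s-1,q'}}\lesssim\|U\|_s$.

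The functions $z_\pm=Dv\pm i\partial_tv$ satisfy
$$z_\pm(t)=e^{\mp itD}z_\pm(0)\mp i\int_0^te^{\mp i(t-t')D}Pv(t')\,dt'.$$
Both terms are $O(\|U\|_s)$ in $L^2_tW^{s'-1,q}$. For the integral this follows from Lemma \ref{disp} and Young's inequality in time. For the first term it follows from the same two facts and the $TT^*$ argument.

Finally, we have
$$\Big\|\int e^{\pm itD}W^{1/2}f(t)\,dt\Big\|_{H^\sigma}\lesssim\|f\|_{L^2_tH^\sigma}\qquad(0\le\sigma\le2).$$
For $\sigma=0$ this is dual to Proposition \ref{smooth}. For $\sigma=2$ it follows by applying $\Delta$, and in general by interpolation. Taking $\sigma=s-1$, we see that $e^{\pm itD}z_\pm(t)$ converges in $H^{s-1}$ as $t\to\infty$ and as $t\to-\infty$.
\end{proof}

\section{The proof of Theorem 1.1}

\subsection{Null form estimates}

We recall the estimates of Gavrus, Jao and Tataru, which are collected in \cite[Section 1.3]{GJT}. Consider a metric $-dt^2+\mathbf h$ on $[0,1]\times\R^2$, where $\mathbf h$ is smooth, Euclidean off a fixed ball, and sufficiently close to the Euclidean metric in $C^3$. Let $\Box$ be its wave operator and $\mathcal Q$ its null form. Fix $\frac12<\theta<s'-\frac12$.

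Write $X^\sigma$ and $Y^\sigma$ for the spaces $X^{\sigma,\theta}$ and $X^{\sigma-1,\theta-1}$ of \cite{GJT}. For $s'\le\sigma\le3$ we have
$$X^\sigma\subset C_tH^\sigma\cap C^1_tH^{\sigma-1},\qquad L^2_tH^{\sigma-1}\subset Y^\sigma,$$
and
\begin{align}
\|v\|_{X^\sigma}&\lesssim\|v[0]\|_\sigma+\|\Box v\|_{Y^\sigma},\label{g1}\\
\|vw\|_{X^\sigma}+\|\mathcal Q(v,w)\|_{Y^\sigma}&\lesssim\|v\|_{X^{s'}}\|w\|_{X^\sigma}+\|v\|_{X^\sigma}\|w\|_{X^{s'}},\label{g2}\\
\|vf\|_{Y^\sigma}&\lesssim\|v\|_{X^{s'}}\|f\|_{Y^\sigma}+\|v\|_{X^\sigma}\|f\|_{Y^{s'}},\label{g3}\\
\|G(v)\|_{X^\sigma}&\lesssim\|v\|_{X^\sigma}.\label{g4}
\end{align}
In \eqref{g4}, $G$ is smooth with $G(0)=0$, and $\|v\|_{X^{s'}}$ is small. The constant depends on finitely many derivatives of $G$.

Suppose that $G(x,v)$ is smooth and compactly supported in $x$. We may apply \eqref{g4} to the pair $(\xi,v)$, where $\xi$ is a small multiple of a cutoff of the coordinate function $x$. This gives
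\begin{equation}\label{g5}
\|G(x,v)\|_{X^\sigma}\lesssim1+\|v\|_{X^\sigma}.
\end{equation}

\subsection{One time step}

Let $h>0$ be a small constant, fixed in the next proof. Let $\{x_c\}$ be a maximal $h$-separated subset of $\Hp$. Choose a partition of unity $\chi_c$ supported in $B(x_c,2h)$, and cutoffs $\tilde\chi_c$ equal to $1$ on $B(x_c,4h)$ and supported in $B(x_c,5h)$. We take their derivatives to be bounded uniformly in $c$. By bounded geometry,
$$\|U\|_\sigma^2\sim\sum_c\|\chi_cU\|_\sigma^2,\qquad\|W^{1/2}U\|_\sigma^2\sim\sum_cW(x_c)\|\chi_cU\|_\sigma^2,$$
and the same holds with $\tilde\chi_c$. Define
$$[U]=\sup_c\|\chi_cU\|_{s'}+\|W^{1/2}U\|_s.$$
Note that $\|v_0\|_{L^\infty}\lesssim[U]\lesssim\|U\|_s$ for $U=(v_0,v_1)$.

\begin{lemma}\label{step}
There are $h,\varepsilon_1>0$ such that, if $\|U\|_s\le\varepsilon_1$, the equation of Lemma \ref{master} has a solution on $[0,h]$ with $v[0]=U$ and
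\begin{equation}\label{onestep}
\sup_{0\le t\le h}\|v[t]-S(t)U\|_s\lesssim[U]^2.
\end{equation}
The solution lies in $C([0,h];H^s\times H^{s-1})$ and is a Lipschitz function of $U$. It remains in $H^3\times H^2$ if $U$ belongs to that space.
\end{lemma}

\begin{proof}
{\bf Step 1. The problem in a chart.} Take normal coordinates at $x_c$, and rescale space and time by $h$. Outside the rescaled ball of radius $10$, interpolate the metric to the Euclidean one, and cut off the coefficients of $P$ and $\mathcal N$. The resulting metric does not depend on $c$, and it satisfies the hypotheses of Section 5.1 when $h$ is small. We obtain an equation
$$\Box v=P_cv-\mathcal N_c(v),$$
which we solve with data $\tilde\chi_cU$.

Let $\sigma\in\{s',s,3\}$. The rescaled coefficients of $P_c$ are $O(h)$ with all derivatives, so
$$\|P_cv\|_{Y^\sigma}\le Ch\|v\|_{X^\sigma},$$
where $C$ is independent of $h$ and $c$. Fix $h$ so that this term can be absorbed in \eqref{g1}.

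We have $\|v\|_{Y^\sigma}+\|\nabla v\|_{Y^\sigma}\lesssim\|v\|_{X^\sigma}$. So Lemma \ref{master}, \eqref{g2}, \eqref{g3} and \eqref{g5} give, when $\|v\|_{X^{s'}}$ is small,
\begin{equation}\label{tame}
\|\mathcal N_c(v)\|_{Y^\sigma}\lesssim\Big(\|v\|_{X^{s'}}^2+W(x_c)^{1/2}\|v\|_{X^{s'}}\Big)\|v\|_{X^\sigma}.
\end{equation}
The same estimates and the mean value formula show that $\mathcal N_c:X^s\to Y^s$ has a small Lipschitz constant on a small ball.

The Picard iterates therefore converge in $X^s$ to a solution $v_c$, which is a Lipschitz function of the data. By \eqref{tame}, the iterates and their limit have $X^\sigma$ norm $O(\|\tilde\chi_cU\|_\sigma)$ for each of the three values of $\sigma$.

Let $v_c^{\rm lin}$ solve $\Box v=P_cv$ with the same data. Since $\|\tilde\chi_cU\|_{s'}\lesssim[U]$, estimates \eqref{g1} and \eqref{tame} give
\begin{equation}\label{cell}
\|v_c-v_c^{\rm lin}\|_{X^s}\lesssim\Big([U]^2+W(x_c)^{1/2}[U]\Big)\|\tilde\chi_cU\|_s.
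\end{equation}

{\bf Step 2. Gluing.} On the cone $\{d(x,x_c)+t<4h,\ 0\le t\le h\}$, the equation and the data in the chart are the original ones. By induction and finite speed of propagation for the linear wave equation, the Picard iterates of two charts agree on the intersection of their cones. So the $v_c$ glue to a solution $v$ on $[0,h]\times\Hp$. In the same way, $v_c^{\rm lin}[t]=S(t)U$ on the cone.

The cone contains $[0,h]\times\operatorname{supp}\chi_c$. Squaring \eqref{cell} and summing over $c$, we get
$$\|v[t]-S(t)U\|_s\lesssim[U]^2\|U\|_s+[U]\,\|W^{1/2}U\|_s\lesssim[U]^2.$$
Continuity in time, Lipschitz dependence and the $H^3\times H^2$ bound follow by the same summation.
\end{proof}

\subsection{Close the bootstrap}

For $|t|\le h$, finite speed of propagation gives $\chi_cS(t)U=\chi_cS(t)(\tilde\chi_cU)$. Hence
\begin{equation}\label{shift}
[S(t)U]\lesssim[U]\qquad(|t|\le h).
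\end{equation}
Since $q>2$, we also have $\sup_c\|\chi_cU\|_{s'}\lesssim\|U\|_{W^{s',q}\times W^{s'-1,q}}$. By \eqref{shift} and Proposition \ref{strich},
\begin{equation}\label{discrete}
\sum_{j\ge0}[S(jh)U]^2\lesssim\int_\R[S(t)U]^2dt\lesssim\|U\|_s^2.
\end{equation}

Apply Lemma \ref{step} repeatedly, and put $U_j=v[jh]$. As long as $\|U_j\|_s\le\varepsilon_1$, we have $U_{j+1}=S(h)U_j+Z_j$ with $\|Z_j\|_s\lesssim[U_j]^2$. Thus
$$U_j=S(jh)U+\sum_{i<j}S\big((j-1-i)h\big)Z_i.$$
Let
$$M_l=\max_{j\le l}\|U_j\|_s+\Big(\sum_{j\le l}[U_j]^2\Big)^{1/2}.$$
By \eqref{discrete} and Minkowski's inequality, $M_0\le C\varepsilon$ and $M_{l+1}\le C\varepsilon+CM_l^2$. If $\varepsilon_0$ is small, induction gives $M_l\le2C\varepsilon\le\varepsilon_1$ for every $l$. So the solution exists for all $t\ge0$.

By \eqref{onestep} and \eqref{shift}, we have $\|v[t]\|_s\lesssim\varepsilon$ and $\|v(t)\|_{L^\infty}\lesssim[U_j]$ for $jh\le t\le(j+1)h$. Since $\sum_j[U_j]^2\lesssim\varepsilon^2$ and $d(u,Q)\le|v|$, this proves \eqref{bound} and \eqref{unif}.

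The series $U^+=U+\sum_iS(-(i+1)h)Z_i$ converges absolutely in $\|\cdot\|_s$, and $\|v[t]-S(t)U^+\|_s\to0$ as $t\to\infty$. By Proposition \ref{strich}, $S(t)U^+$ is asymptotic to a free wave. Negative times follow by time reversal.

Finally, solutions in $H^3\times H^2$ have bounded first derivatives, so they are unique by the energy estimate for differences. The assertion about limits follows from the Lipschitz dependence in Lemma \ref{step}. \qed

\section{The proof of Theorem 1.2}

We use Trudinger's inequality in the form
\begin{equation}\label{Tr}
\|f\|_{L^p(\Hp)}\le C\sqrt p\,\|f\|_{H^1}\qquad(2\le p<\infty).
\end{equation}
It follows by summing the Euclidean inequality over unit balls.

\subsection{Energy and charge}

We prove (a). Let $\varrho=d(\cdot,\Sigma)$, and let $\pi$ be the nearest point projection onto $\Sigma$. In Fermi coordinates $(\pi,\varrho,\vartheta)$ the metric of $\mathbb H^n$ is
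$$\cosh^2\!\varrho\ g_\Sigma+d\varrho^2+\sinh^2\!\varrho\ d\vartheta^2.$$
The Killing field $K=\partial_\vartheta$ has length $\sinh\varrho$ and vanishes on $\Sigma$.

Let $u$ be a smooth solution whose data equal $(Q,0)$ off a compact set. By finite speed of propagation, this property persists. The current $\langle\partial_\alpha u,K(u)\rangle$ is divergence free, and it vanishes where $u=Q$. So the quantities
$$\mathcal E=\frac12\int\big(|\partial_tu|^2+|du|^2-|dQ|^2\big),\qquad J=\int\langle\partial_tu,K(u)\rangle$$
are conserved.

From now on $\varrho$ denotes $\varrho(u(t,\cdot))$, and $\|\cdot\|$ is the norm of $L^2(\Hp)$. We have $|du|^2\ge|\nabla\varrho|^2+|d(\pi u)|^2$. The map $\pi u$ equals $Q$ off a compact set. Since the energy is convex along geodesic homotopies in $\Sigma$, the energy of $\pi u$ is at least that of $Q$. Therefore
$$\|\partial_tu\|^2+\|\nabla\varrho\|^2\le2\mathcal E.$$
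By the spectral gap, $\|\varrho\|\le2\|\nabla\varrho\|$, and so $\|\partial_tu\|\,\|\varrho\|\le2\mathcal E$. Also $|J|\le\|\partial_tu\|\,\|\sinh\varrho\|$. This has two consequences at each time:
\begin{align}
&\sup_x\varrho\le R\quad\Longrightarrow\quad|J|\le2\mathcal E\,\frac{\sinh R}{R},\label{J1}\\
&|J|\le2\mathcal E+\sqrt{2\mathcal E}\,\|\sinh\varrho-\varrho\|.\label{J2}
\end{align}
By H\"older's inequality and \eqref{Tr},
\begin{equation}\label{J3}
\|\sinh\varrho-\varrho\|\le\|\varrho\|_{L^4}\sum_{k\ge3}\frac{\|\varrho\|_{L^{4(k-1)}}^{k-1}}{k!}\le C(\mathcal E)\|\varrho\|_{L^4}.
\end{equation}
Since $d(u,Q)\ge\varrho$, estimates \eqref{J1}--\eqref{J3} prove (a) for any data with
\begin{equation}\label{goal}
J>2\mathcal E\,\frac{\sinh R}{R}.
\end{equation}

To find such data, fix a nonzero $\phi\ge0$ in $C_c^\infty(\Hp)$. For $\kappa>0$ put
$$I=\int\sinh^2(\kappa\phi),\qquad\omega=\kappa\|\nabla\phi\|\,I^{-1/2}.$$
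Let $u_0$ have Fermi coordinates $(Q,\kappa\phi,0)$, and let $u_1=\omega K(u_0)$. These data are smooth, and
$$J=\omega I,\qquad2\mathcal E=2\omega^2I+\int\sinh^2(\kappa\phi)|dQ|^2.$$
Since $I$ grows exponentially in $\kappa$, we may fix $\kappa$ so large that $3\omega\sinh R<R$.

Now move $\phi$ towards infinity by isometries of $\Hp$. This changes neither $I$ nor $\omega$. The last integral tends to zero, because $dQ\in L^2$. Eventually $2\mathcal E\le3\omega^2I=3\omega J$, and \eqref{goal} holds. \qed

\subsection{Time-periodic solutions}

We prove (b). In polar coordinates on the target, \eqref{WM} reads
\begin{gather*}
\varrho_{tt}-\Delta\varrho=\sinh\varrho\cosh\varrho\,(\vartheta_t^2-|\nabla\vartheta|^2),\\
\partial_t(\sinh^2\!\varrho\ \vartheta_t)=\operatorname{div}(\sinh^2\!\varrho\ \nabla\vartheta).
\end{gather*}
For $(\varrho,\vartheta)=(\psi(x),\omega t)$ the system reduces to
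\begin{equation}\label{ell}
-\Delta\psi=\omega^2\sinh\psi\cosh\psi.
\end{equation}
Let $H(\psi)=\frac{\omega^2}2(\sinh^2\psi_+-\psi_+^2)$. On radial $H^1$ functions consider
$$\mathcal I(\psi)=\frac12\int\big(|\nabla\psi|^2-\omega^2\psi^2\big)-\int H(\psi).$$
As $\omega^2<\frac14$, the quadratic part is equivalent to $\|\psi\|_{H^1}^2$. For $\psi\ge0$ the Taylor series of $H$ starts at order four and has nonnegative coefficients. So $\psi H'(\psi)\ge4H(\psi)\ge0$. By \eqref{Tr}, $\mathcal I$ is of class $C^1$ and $\int H(\psi)=O(\|\psi\|_{H^1}^4)$ near zero. Hence $\mathcal I$ has the mountain pass geometry, and its Palais--Smale sequences are bounded.

Radial functions satisfy $|\psi(r)|\lesssim e^{-r/2}\|\psi\|_{H^1}$ for $r\ge1$. So the radial $H^1$ space embeds compactly in $L^p$ for $2<p<\infty$. By \eqref{Tr}, the series of $H'(\psi)$ converges in $L^2$ uniformly on bounded sets. Thus $\psi\mapsto H'(\psi)$ is a compact map into $L^2$, and the Palais--Smale condition holds.

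The mountain pass theorem \cite{AR} gives a nonzero radial solution of $-\Delta\psi-\omega^2\psi=H'(\psi)$. Testing against the negative part shows that $\psi\ge0$, so $\psi$ solves \eqref{ell}. Since $H'(\psi)\in L^2$, we get $\psi\in H^2\subset L^\infty$, and then $\psi\in H^k$ for every $k$.

In normal coordinates the wave map is $\psi(x)(\cos\omega t,\sin\omega t)$, so it is smooth. Its energy is $\frac12\int(|\nabla\psi|^2+\omega^2\sinh^2\psi)$, which is finite. \qed

\subsection{The endpoint $s=1$}

We prove (c). Let $\gamma$ be a unit speed geodesic line in $N=\mathbb H^n$ with $\gamma(0)=Q$. For every real free wave $w$, the map $\gamma(w)$ is a wave map, and its distance from $Q$ is $|w|$.

Fix $\delta>0$, and choose points $x_j$ with $d(o,x_j)=10^j$, $j\ge1$. Since $H^1\not\subset L^\infty$, there are smooth free waves $w_j$ such that $w_j[j]$ is supported in $B(x_j,1)$, $\|w_j[j]\|_1\le2^{-j}\delta$, and $w_j(j,x_j)=j$.

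By finite speed of propagation, the sum $w=\sum_jw_j$ is locally finite, and $w(j,x_j)=j$ for all $j$. By conservation of energy, $\|w[0]\|_1\lesssim\delta$. \qed

\end{document}
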